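\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\Harm}{Harm}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm:main}{Theorem \ref{thm:main}}
\numberwithin{equation}{section}

\begin{document}

\title{Measurable rigidity without injectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The measurable rigidity theorem of Sullivan and Tukia concerns equivariant boundary maps which are essentially injective.
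We determine what happens for Fuchsian lattices when this hypothesis is dropped.
Let $\rho$ be an arbitrary homomorphism from a Fuchsian lattice onto a non-elementary Fuchsian group.
We shall show that a $\rho$-equivariant measurable map of the circle is either totally singular or, up to complex conjugation, an inner function.
Thus non-singularity at infinity characterises the homomorphisms induced by holomorphic or antiholomorphic maps.
The proof turns absolute continuity into an inequality between Harder--Narasimhan slopes of flat bundles.
\end{abstract}
\maketitle

\section{Introduction}

A homomorphism between discrete groups of M\"obius transformations can be studied through the map which it induces at infinity.
For an isomorphism between cocompact Fuchsian groups this map is a homeomorphism of the circle, and by Mostow \cite{Mo} and Kuusalo \cite{Ku} it is either singular or a M\"obius transformation.

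Sullivan \cite{Su1} and Tukia \cite{Tu} discovered that continuity plays no role in this dichotomy.
If $G$ is of divergence type, a measurable, essentially injective and essentially directly measurable map conjugating $G$ to a group $H$ is either totally singular with respect to the Patterson--Sullivan measures or the restriction of a M\"obius transformation.
Jeon and Ohshika \cite{JO} used Cannon--Thurston maps to verify these hypotheses for finitely generated Kleinian groups with homeomorphic quotients.
The theorem has been extended to other spaces by Yue \cite{Yu}, Kim and Oh \cite{KO}, and Kim and Zimmer \cite{KZ}.
In all these results the boundary map is injective on a conull set.

On the other hand, every non-elementary homomorphism $\rho$ of a lattice has a measurable equivariant boundary map (see \cite{BM}).
If $\rho$ has a kernel, this map is not essentially injective, and the dichotomy can fail.
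Indeed, a holomorphic branched covering between closed Riemann surfaces lifts to an equivariant {\it inner function}, that is, a holomorphic self-map of the unit disc $\D$ whose boundary values have modulus one almost everywhere.
Its boundary function sends the Lebesgue measure to an equivalent measure.

We shall show that, for Fuchsian lattices, holomorphic and antiholomorphic maps account for every failure.
Let $m$ be the normalised Lebesgue measure on $S^1=\partial\D$.

\begin{thm}\label{thm:main}
Let $G$ be a Fuchsian group of finite covolume, and $\rho$ a homomorphism from $G$ onto a non-elementary Fuchsian group $H$.
Let $f:S^1\to S^1$ be a measurable map such that $f\circ g=\rho(g)\circ f$ almost everywhere for every $g\in G$.
Then exactly one of the following holds.
\begin{enumerate}
\item The map $f$ is totally singular: there is a Borel set $A$ with $m(A)=1$ and $m(f(A))=0$.
\item Either $f$ or $\bar f$ is the boundary function of an inner function.
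The Poisson integral of $f$ is then a $\rho$-equivariant map $\D\to\D$, so that $\rho$ is induced by a holomorphic or antiholomorphic map of orbifolds $\D/G\to\D/H$.
\end{enumerate}
\end{thm}

For example, suppose that $\rho$ is a surjection between closed surface groups which has degree zero, or which has degree $\pm1$ and lowers the genus.
Then its boundary map is totally singular for every choice of the two hyperbolic metrics.

The core of the theorem is a statement about Brownian motion.
Let $Y=\D/H$ be a closed hyperbolic surface, $X$ a closed Riemannian manifold, and $\rho:\pi_1(X)\to H$ a surjection.
The covering of $X$ corresponding to $\ker\rho$ has $S^1$ as its boundary at infinity, and so it determines a harmonic measure on $S^1$.

\begin{thm}\label{thm:harm}
Suppose that $X$ is a closed Riemann surface, or more generally a compact K\"ahler manifold.
Then the harmonic measure is absolutely continuous with respect to $m$ if and only if $\rho$ is induced by a holomorphic or antiholomorphic map $X\to Y$.
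\end{thm}

This is the Brownian counterpart of the singularity conjecture for finitely supported random walks.
That conjecture was recently proved for cocompact Fuchsian groups by B\'enard \cite{Be} and by Kosenko and Tiozzo \cite{KT}, and for cocompact Kleinian groups by Bogachev \cite{Bo}.
The proofs for Fuchsian groups use the fact that the walk has finitely many states in a fundamental domain.
This gives rationality in a twisting character in \cite{Be}, and finite rank across a geodesic in \cite{KT}.
Neither is available for Brownian motion, where absolutely continuous examples exist and have to be recognised.
For actions of maximal Euler number, harmonic measures were described by Adachi, Matsuda and Nozawa \cite{AMN}.

Together with \cite{JO}, our theorem also applies to quasi-Fuchsian and singly degenerate targets.

\begin{cor}\label{cor:klein}
Let $H$ be a Kleinian closed surface group whose domain of discontinuity has an invariant simply connected component $\Omega$.
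Let $\rho$ be a homomorphism from a Fuchsian lattice onto $H$, and $f:S^1\to\Lambda_H$ a measurable equivariant map.
Then either $f_*m$ is singular with respect to the harmonic measure of $\Omega$, or $f$ is the boundary function of an equivariant holomorphic or antiholomorphic map $\D\to\Omega$.
\end{cor}

As in Sullivan's argument and in \cite{KT}, ergodicity first shows that a certain geodesic current is a multiple of the Liouville current.
Without injectivity this does not say that $f$ preserves cross ratios.
We use it instead to compare two transfer operators, and deduce that a flat bundle with many holomorphic sections on $Y$ has many harmonic sections on $X$.
Tensor powers then show that a flat bundle which is unstable on $Y$ is unstable on $X$ or on its conjugate.
A destabilising subbundle of a suitable extension produces the holomorphic map.
The passage from harmonic sections to instability uses the complex structure of $X$, and we do not settle the corresponding question when $G$ is a lattice in $\mathrm{PSL}(2,\C)$.

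Our Markov partition is that of Bowen and Series \cite{BS}.
Transfer operators on holomorphic functions and period integrals are familiar from \cite{Po,BLZ}, and twisting by characters is used in \cite{Be}.
A different relation between Brownian motion and slopes of flat bundles, through Lyapunov exponents, is given in \cite{DD}.

\section{Preliminaries}

\subsection{Boundary maps}
Let $G$, $H$ and $\rho$ be as in Theorem \ref{thm:main}.
By Hopf's theorem, $G$ acts ergodically on $S^1$ and on $S^1\times S^1$.
We write $m_z$ for the harmonic measure of $\D$ at $z$, and call $f$ {\it non-singular} if $f_*m\ll m$.

\begin{lem}\label{basic}
\begin{enumerate}
\item An equivariant measurable map is either totally singular or non-singular.
\item Two non-singular equivariant maps coincide almost everywhere.
\item If a non-singular equivariant map exists, then $H$ is a lattice.
\item The boundary function $\Phi^*$ of an equivariant holomorphic or antiholomorphic map $\Phi:\D\to\D$ takes values in $S^1$ almost everywhere and is non-singular.
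\end{enumerate}
\end{lem}
\begin{proof}
(1) If $B$ is a Borel null set with $m(f^{-1}B)>0$, then $HB$ is null and $f^{-1}(HB)$ is conull by ergodicity.

(2) Otherwise $f_1\ne f_2$ almost everywhere, and $(f_1(\xi),f_2(\xi),f_1(\eta))$ is a triple of distinct points for almost every $(\xi,\eta)$.
Since $H$ acts properly on such triples, ergodicity puts almost all of them in one $H$-orbit.
Then $(f_1)_*m$ has an atom, which is absurd.

(3) For the same reason, $f_*m$ gives no mass to the complement of the limit set of $H$.
A finitely generated Fuchsian group whose limit set has positive measure is a lattice.

(4) As $H$ is non-elementary, $\Phi$ is not constant.
If $|\Phi^*|<1$ on a set of positive measure, then by ergodicity $\Phi^*$ takes almost all its values in one $H$-orbit.
It is then constant on a set of positive measure, which is impossible.
Finally, composing harmonic functions with $\Phi$ shows that $\Phi^*$ sends $m$ to $m_{\Phi(0)}$.
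\end{proof}

\subsection{Harmonic measures}\label{harm}
From here to the end of Section \ref{unstable}, $X$ and $Y=\D/H$ are closed hyperbolic Riemann surfaces, $g$ is the genus of $Y$, and $\rho:\pi_1(X)\to H$ is surjective.
Let $Z\to X$ be the covering corresponding to $\ker\rho$.
Fix a smooth $H$-equivariant map $F:Z\to\D$.
It is a proper quasi-isometry with bounded derivatives, and it identifies the Gromov boundary of $Z$ with $S^1$.
Set $\delta(x)=1-|F(x)|$.
Since $H$ has critical exponent $1$, the function $\delta^p$ is integrable on $Z$ for $p>1$.
For a smooth function $\beta$ on $\widehat\C$ we write $\widetilde\beta=\beta\circ F$.
Then
\begin{equation}\label{cutoff}
|\nabla\widetilde\beta|+|\Delta\widetilde\beta|\le C\delta .
\end{equation}

Since $H$ is not amenable, the Laplacian $\Delta$ has a bounded inverse on $L^2(Z)$ by \cite{Br}.
For $\varphi\in C^\infty(S^1)$ with a smooth extension $\beta$, set
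\begin{equation}\label{poisson}
u_\varphi=\widetilde\beta-\Delta^{-1}(\Delta\widetilde\beta).
\end{equation}
The last term belongs to $W^{1,2}(Z)$, and it tends to zero at infinity by local elliptic estimates.
Hence $u_\varphi$ is the unique harmonic function with boundary values $\varphi$, and it has finite Dirichlet integral.
By the maximum principle, $u_\varphi(x)=\int\varphi\,d\nu_x$ for a probability measure $\nu_x$, which is the {\it harmonic measure} at $x$.
We have $\nu_{hx}=h_*\nu_x$, and these measures are mutually equivalent by Harnack's inequality.
This construction applies to a closed manifold $X$ of any dimension.
We fix $x_0\in Z$ and put $\nu=\nu_{x_0}$.

\begin{thm}[Ancona, Doob]\label{doob}
There is a symmetric function $\theta$ on $S^1\times S^1$, lying between positive constants on each compact set off the diagonal, such that for $\varphi\in C^\infty(S^1)$,
$$\int_Z|\nabla u_\varphi|^2=\iint|\varphi(\xi)-\varphi(\eta)|^2\,\theta(\xi,\eta)\,d\nu(\xi)\,d\nu(\eta).$$
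\end{thm}
\begin{proof}
Doob \cite{Do} proved this formula on the Martin boundary of any Green space, with $\theta$ a constant multiple of the Na\"im kernel.
The surface $Z$ is Gromov hyperbolic and has bounded geometry and a spectral gap.
By Ancona \cite[Chapter V]{An}, its Martin boundary is therefore $S^1$, and its Green function is multiplicative along geodesics up to bounded factors.
The latter property gives the bounds on $\theta$.
\end{proof}

Absolute continuity will be used only through the following lemma.

\begin{lem}\label{naim}
Suppose that $\nu\ll m$.
\begin{enumerate}
\item There is $c>0$ such that, for $\varphi,\psi\in C^\infty(S^1)$ with disjoint supports,
$$-\int_Z\nabla u_\varphi\cdot\nabla u_\psi=c\oint\oint\frac{\varphi(\xi)\psi(z)}{(\xi-z)^2}\,d\xi\,dz .$$
\item There is a superharmonic function $b$ on $Z$ with $C^{-1}\delta\le b\le C\delta$.
\end{enumerate}
\end{lem}
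\begin{proof}
By polarisation, the left side of (1) is the integral of $\varphi(\xi)\psi(z)$ against the measure $2\theta\,\nu\otimes\nu$.
This measure is therefore $H$-invariant off the diagonal.
It is absolutely continuous, so by ergodicity it is a multiple of the invariant measure $|d\xi||dz|/|\xi-z|^2=d\xi\,dz/(\xi-z)^2$.
This proves (1).

Let $k=d\nu/dm$.
It follows that $k(\xi)k(z)$ lies between positive constants almost everywhere on the product of any two disjoint closed arcs.
By Fubini's theorem, $k$ lies between positive constants almost everywhere.
By equivariance and Harnack's inequality, $C^{-1}m_{F(x)}\le\nu_x\le Cm_{F(x)}$ for all $x$.
For two disjoint closed arcs $B_1,B_2$, the function $b(x)=\min\{\nu_x(B_1),\nu_x(B_2)\}$ satisfies (2).
\end{proof}

\subsection{Slopes of flat bundles}
Let $\cV$ be a holomorphic bundle of rank $r$ on a closed Riemann surface $\Sigma$ of genus $g_\Sigma\ge2$.
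Its {\it slopes} $\mu_{\max}=\mu_1\ge\dots\ge\mu_r=\mu_{\min}$ are the slopes of the quotients of its Harder--Narasimhan filtration, repeated according to their ranks.
We put
$$\|\cV\|=\Big(\sum_i\mu_i^2\Big)^{1/2},\qquad d^+(\cV)=\sum_i\max\{\mu_i,0\}.$$
Thus $d^+(\cV)$ is the largest degree of a subsheaf.
We need the following standard facts; see \cite{NS} and \cite[Sections 6--8]{AB}.
\begin{enumerate}[(S1)]
\item We have $d^+(\cV)-(g_\Sigma-1)r\le h^0(\cV)\le d^+(\cV)+r$.
The first inequality is Riemann--Roch, applied to a subbundle of largest degree.
The second holds because a semistable bundle of slope $\mu\ge0$ has no non-zero section vanishing at $\lfloor\mu\rfloor+1$ points.
\item The slopes of $\cV\otimes\cV'$ are the sums $\mu_i+\mu_j'$, and those of $\cV^*$ are the $-\mu_i$.
\item In a holomorphic family of bundles, the values of $\mu_{\max}$ and $d^+$ near a given parameter do not exceed their values at that parameter.
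\item A stable bundle has a Hermitian metric whose Chern connection has constant central curvature.
For fixed rank and degree, such connections form a compact set modulo unitary gauge transformations, since they correspond to unitary representations of a central extension of $\pi_1(\Sigma)$.
A unitary flat bundle is semistable of degree zero.
\end{enumerate}

A finite-dimensional complex representation $\sigma:H\to\mathrm{GL}(V)$ defines flat bundles on $Y$, on $X$ and on the conjugate surface $\bar X$.
We denote the underlying holomorphic bundles by $\sigma_Y$, $\sigma_X$ and $\sigma_{\bar X}$.
They have degree zero.
The group $H$ acts on $V$-valued functions and forms on $\D$ or $Z$ by $h\cdot u=\sigma(h)(h^{-1})^*u$.
Let $\Harm(\sigma)$ be the space of invariant $V$-valued harmonic functions on $Z$.

For $u\in\Harm(\sigma)$, the form $\partial u$ is closed, and it defines a class in the twisted de Rham group $H^1(X,\sigma)$.
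If this class vanishes, say $\partial u=dv$, then $v$ is holomorphic and $u-v$ is antiholomorphic.
Therefore
\begin{equation}\label{hodge}
\dim\Harm(\sigma)\le h^0(\sigma_X)+h^0(\sigma_{\bar X})+2g_X\dim V .
\end{equation}

\subsection{A Markov partition}\label{markov}
Tile the hyperbolic plane by regular right-angled $(2g+2)$-gons.
Map the reflection group of a tile to $(\Z/2)^2$ by sending the reflections in consecutive sides alternately to the two generators.
The kernel uniformises a closed oriented surface of genus $g$.
Each line of the tiling projects to a closed curve which crosses another such curve exactly once, and which is hence non-zero in homology.
An orientation-preserving homeomorphism identifies this surface with $Y$, and induces an equivariant homeomorphism between the circles at infinity.
We use it to transfer all the arcs constructed below to $\partial\D$.

Let $t$ be a tile, with sides $e_i$ numbered counterclockwise modulo $2g+2$.
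Let $A_i$ be the closed arc which the line through $e_i$ separates from $t$.
Set $C_i=A_{i-1}\cap A_i$, and let $S_i$ be the closure of $A_i\setminus(C_i\cup C_{i+1})$.
The arcs $C_1,S_1,C_2,S_2,\dots$ partition the circle in this order.
If $e_i$ is the side $e'_j$ of the adjacent tile $t'$, then $A'_{j+1}=A_{i-1}$ and $A'_{j-1}=A_{i+1}$, and $A_j'$ is complementary to $A_i$.
Hence
\begin{equation}\label{children}
C_i=S'_{j+1}\cup C'_{j+2},\qquad S_i=S'_{j+2}\cup C'_{j+3}\cup\dots\cup C'_{j-2}\cup S'_{j-2}.
\end{equation}
We call the arcs on the right the {\it children} of the arc on the left.
Let $\cJ$ be the set of the arcs $C_i,S_i$ of all tiles, each labelled by its tile and side.
The group $H$ acts freely on $\cJ$ with finitely many orbits.

We can enlarge each $J\in\cJ$ equivariantly to a closed arc $J^+\ne S^1$ so that
\begin{equation}\label{nest}
J\subset\Int J^+,\qquad K^+\subset\Int J^+\quad\text{for every child $K$ of $J$}.
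\end{equation}
Indeed, the density of the visual metric from the centre of $t'$ with respect to that from the centre of $t$ is at least $1$ on $A_i$.
It is at least some $\Lambda>1$ on the compact subset $S_i\cup C'_{j+2}$ of $\Int A_i$.
It suffices to enlarge $S_i$ by $\epsilon$ and $C_i$ by $\sqrt\Lambda\,\epsilon$ in the visual metric of their tile, with $\epsilon$ small.

For a closed arc $B$, let $D_B\subset\widehat\C$ be the open round disc orthogonal to $S^1$ with $D_B\cap S^1=S^1\setminus B$, and put $Z_B=F^{-1}(D_B)$.
By \eqref{nest} and the finiteness of $\cJ/H$, the geodesics bounding $D_{J^+}\cap\D$ and $D_{K^+}\cap\D$ are a definite distance apart.
Consequently, as $K$ runs over the descendants of $J$ of generation $k$, the diameters of the discs $\widehat\C\setminus D_{K^+}$ tend to zero uniformly as $k\to\infty$.

Finally, let $P$ be the set of endpoints of the lines of the tiling.
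It consists of finitely many $H$-orbits.
For $p\in P$, let $\gamma_p$ be the generator of the stabiliser of $p$ which has $p$ as its attracting fixed point, and let $p'\in P$ be its repelling fixed point.
As we saw, $\gamma_p$ is non-zero in $H_1(Y,\Z)$.

\section{Harmonic sections}\label{sections}

In this section we shall prove the following comparison.

\begin{prop}\label{compare}
Suppose that $\nu\ll m$.
For every representation $\sigma:H\to\mathrm{GL}(V)$ there is a unitary character $\chi$ of $H$ such that
$$h^0((\sigma\otimes\chi)_Y)\le\dim\Harm(\sigma\otimes\chi).$$
\end{prop}

A holomorphic section has a boundary distribution, and one would like to integrate it against $\nu_x$.
We do not know that the density of $\nu_x$ is smooth enough for this, so we shall use transfer operators instead.

For a closed arc $B$, let $\cZ(B)$ be the Hilbert space of square integrable harmonic functions on $Z_B$.
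Let $\cY(B)$ be that of square integrable holomorphic $1$-forms on $D_B$.
We call a harmonic function on $Z$ {\it regular} at $\xi\in S^1$ if it is square integrable on $F^{-1}(U)$ for some neighbourhood $U$ of $\xi$.

\begin{lem}\label{analysis}
\begin{enumerate}
\item If $B'\subset\Int B$, the restrictions $\cZ(B')\to\cZ(B)$ and $\cY(B')\to\cY(B)$ are compact.
\item A harmonic function on $Z$ which is regular at every point is zero.
\item A harmonic function on $Z$ which is regular outside two points $p,q$ is uniquely the sum of one regular outside $p$ and one regular outside $q$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The closure of $D_B$ lies in $D_{B'}$, which settles the case of $\cY$.
Take a real $\beta\in C_c^\infty(D_{B'})$ equal to $1$ on $D_B$.
The support of $\widetilde\beta$ is at positive distance from the complement of $Z_{B'}$.
For $u\in\cZ(B')$, interior estimates therefore give $\widetilde\beta u\in W^{1,2}(Z)$.
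The spectral gap, integration by parts and \eqref{cutoff} give
$$\int_{Z_B}|u|^2\le C\int|\nabla(\widetilde\beta u)|^2=C\int|\nabla\widetilde\beta|^2|u|^2\le C'\int_{\supp\widetilde\beta}\delta^2|u|^2 .$$
A weakly null sequence in $\cZ(B')$ is bounded and tends to zero locally uniformly.
As $\delta$ tends to zero at infinity, the last integral tends to zero along it.

(2) Such a function lies in $L^2(Z)$, where $\Delta$ is invertible.

(3) Take $\beta$ equal to $1$ near $p$ and to $0$ near $q$.
By interior estimates, $\Delta(\widetilde\beta u)\in L^2(Z)$.
Then $v=\widetilde\beta u-\Delta^{-1}(\Delta(\widetilde\beta u))$ is harmonic and regular outside $p$, and $u-v$ is regular outside $q$.
Uniqueness follows from (2).
\end{proof}

We now choose the character.
Let $0<\lambda_p<1$ be the multiplier of $\gamma_p$ at $p$.
We claim that, after replacing $\sigma$ by $\sigma\otimes\chi$, the following hold for every $p\in P$.
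\begin{enumerate}[(N1)]
\item No $\lambda_p^{-j}$ with $j=0,1,2,\dots$ is an eigenvalue of $\sigma(\gamma_p)$.
\item A $V$-valued harmonic function on $Z$ which is regular at $p'$ and invariant under a non-trivial power of $\gamma_p$ is zero.
\end{enumerate}
To see this, take a closed arc $B$ with $p\in\Int B$ and $p'\notin B$.
Then $\gamma_pB\subset\Int B$, so the action of $\gamma_p$ followed by restriction is a compact operator on $\cZ(B)\otimes V$.
A function as in (N2) is square integrable on $Z_B$, since $\gamma_p^{-k}D_B$ shrinks to $p'$.
If it is non-zero, so is its restriction to $Z_B$, and the operator has a root of unity as an eigenvalue.
Twisting by $\chi$ multiplies this operator and $\sigma(\gamma_p)$ by $\chi(\gamma_p)$.
Thus (N1) and (N2) exclude only countably many values of $\chi(\gamma_p)$.
Since $\gamma_p$ is non-zero in homology, almost every unitary character will do.
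We assume (N1) and (N2) for the rest of this section.

Let $\cZ$ be the space of families $(u_J)_{J\in\cJ}$ with $u_J\in\cZ(J^+)\otimes V$ and $u_{hJ}=h\cdot u_J$.
It is a finite direct sum of Hilbert spaces.
Define
$$(T_{\cZ}u)_J=\sum_{K\text{ a child of }J}u_K|_{Z_{J^+}} .$$
Define $\cY$ and $T_{\cY}$ in the same way from the spaces $\cY(J^+)$.
Both operators are compact by \eqref{nest} and Lemma \ref{analysis}.
We write $\Fix T=\ker(1-T)$.

\begin{lem}\label{graph}
We have $\dim\Fix T_{\cY}\le\dim\Fix T_{\cZ}$.
\end{lem}
\begin{proof}
For $\varphi\in C^\infty(S^1)$ supported in $J$, put
$$\omega_\varphi=\Big(\oint\frac{\varphi(\xi)\,d\xi}{(\xi-z)^2}\Big)dz\in\cY(J^+).$$
Extending $\varphi$ so that it vanishes on $D_{J^+}$, we see from \eqref{poisson} that $u_\varphi$ agrees on $Z_{J^+}$ with an element of $W^{1,2}(Z)$.
Let $\cG(J)$ be the closure in $\cZ(J^+)\oplus\cY(J^+)$ of the set of these pairs $(u_\varphi,\omega_\varphi)$.
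Both $u_\varphi$ and $\omega_\varphi$ depend equivariantly on $\varphi$, and restriction maps $\cG(K)$ into $\cG(J)$ for each child $K$ of $J$.
Hence the equivariant families with entries in $\cG(J)\otimes V$ form a closed subspace $\cG\subset\cZ\oplus\cY$ invariant under $T_{\cZ}\oplus T_{\cY}$.
Let $T_{\cG}$ be the restricted operator, which is compact.

The projection $\cG\to\cZ$ is injective.
Indeed, let $\beta\in C_c^\infty(D_{J^+})$ and $\psi=\beta|_{S^1}$.
Since $\widetilde\beta-u_\psi\in W^{1,2}(Z)$ and $u_\varphi$ is harmonic, Lemma \ref{naim} gives
$$\int u_\varphi\,\Delta\widetilde\beta=-\int\nabla u_\varphi\cdot\nabla\widetilde\beta=-\int\nabla u_\varphi\cdot\nabla u_\psi=c\oint\psi\,\omega_\varphi .$$
As $\Delta\widetilde\beta\in L^2$, the identity $\int u\,\Delta\widetilde\beta=c\oint\psi\,\omega$ holds for all $(u,\omega)\in\cG(J)$.
If $u=0$, then $\omega$ vanishes on the arc $S^1\setminus J^+$, and so $\omega=0$.

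The projection $\cG\to\cY$ has dense image.
Indeed, suppose that a continuous functional $\alpha$ on $\cY(J^+)$ kills every $\omega_\varphi$.
The function $\xi\mapsto\alpha(dz/(\xi-z)^2)$ is holomorphic outside the closure of $D_{J^+}$ and vanishes on $J$, so it vanishes identically.
Take a coordinate in which $D_{J^+}$ is the unit disc, and expand in powers of $1/\xi$.
We find that $\alpha$ kills every $z^jdz$, so $\alpha=0$.

The first projection embeds $\Fix T_{\cG}$ in $\Fix T_{\cZ}$, and the adjoint of the second embeds $\Fix T_{\cY}^*$ in $\Fix T_{\cG}^*$.
Since $\dim\Fix T=\dim\Fix T^*$ for a compact operator $T$, the lemma follows.
\end{proof}

\begin{lem}\label{periods}
We have $h^0(\sigma_Y)\le\dim\Fix T_{\cY}$.
\end{lem}
\begin{proof}
Let $s:\D\to V$ be holomorphic and invariant.
For a path from $y$ to $y'$ in $\D$, put
$$I(y,y')=\Big(\int_y^{y'}\frac{s(\xi)\,d\xi}{(\xi-z)^2}\Big)dz .$$
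This form is holomorphic off the path, and $h\cdot I(y,y')=I(hy,hy')$.

We shall give a meaning to $I(y,p)$ for $p\in P$.
Take a M\"obius coordinate $\zeta$ in which $p=0$ and $\gamma_p(\zeta)=\lambda_p\zeta$.
For $j\ge1$ and $v\in V$, the element $\gamma_p$ sends $v\,\zeta^{-j-1}d\zeta$ to $\lambda_p^j\sigma(\gamma_p)v\,\zeta^{-j-1}d\zeta$.
By (N1), the operator $1-\gamma_p$ is invertible on the holomorphic forms on any disc $\{r<|\zeta|\le\infty\}$.
Using the geodesic segment as the path, define
$$I(y,p)=(1-\gamma_p)^{-1}I(y,\gamma_py)\quad\text{on }\{|\zeta|>|\zeta(y)|\}.$$
This definition is equivariant.
By Cauchy's theorem,
$$I(y,\gamma_py)-I(y',\gamma_py')=(1-\gamma_p)I(y,y').$$
Hence $I(y,p)=I(y,y')+I(y',p)$ where $|\zeta|$ exceeds both $|\zeta(y)|$ and $|\zeta(y')|$.

Let $J\in\cJ$ run counterclockwise from $p$ to $q$.
Choose $y$ near $p$ and $y'$ near $q$, and join them in the half-plane $\D\setminus\overline{D_{J^+}}$.
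Set
$$\omega_J=-I(y,p)+I(y,y')+I(y',q)\in\cY(J^+)\otimes V .$$
This is independent of the choices, and the family $(\omega_J)$ is equivariant.
The sum over the children of $J$ telescopes to $\omega_J$, so $(\omega_J)\in\Fix T_{\cY}$.

Take the path along the geodesic from $p$ to $q$.
Then $\omega_J$ continues analytically to the complement of the union of this path and two small discs around $p$ and $q$.
Its jump across the middle of the path is $\pm2\pi i\,ds$.
If $\omega_J=0$, then $s$ is constant, and $s=0$ by (N1).
\end{proof}

\begin{lem}\label{glue}
We have $\dim\Fix T_{\cZ}\le\dim\Harm(\sigma)$.
\end{lem}
\begin{proof}
Let $(u_J)\in\Fix T_{\cZ}$.
Then $u_J$ is the sum of the $u_K$ over its descendants $K$ of generation $k$.
This sum is defined on $\bigcap_KZ_{K^+}$, and by Section \ref{markov} these sets increase to $Z$.
Thus $u_J$ extends to a harmonic function $[J]$ on $Z$ which is regular outside $J$.
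The extensions are equivariant, and $[J]$ is the sum of $[K]$ over the children $K$.
For a tile $t$, put $u_t=\sum_i([C_i]+[S_i])$.

We shall first show that $u_t$ does not depend on $t$.
Let $t,t'$ share a side on a line $L$, and give this side the number $1$ in both tiles.
By \eqref{children},
$$u_t=[C_0]+[S_0]+[C_2]+\big([C_1]+[S_1]\big)+\big([C_1']+[S_1']\big).$$
Hence $u_t-u_{t'}=\Xi(t,t')-\Xi(t',t)$, where
$$\Xi(t,t')=[C_2]-[C'_0]-[S'_0].$$
Let $\hat t$ be the tile across $e_2$ from $t$, and $\hat t'$ the tile across $e_0'$ from $t'$.
They share the next side along $L$, to which we again give the number $1$.
Then $e_2=\hat e_0$ and $e'_0=\hat e'_2$, and \eqref{children} gives
$$[C_2]=[\hat S_1]+[\hat C_2],\qquad [C_0']+[S_0']=[\hat S_3']+\dots+[\hat S_0']=[\hat S_1]+[\hat C_0']+[\hat S_0'].$$
Therefore $\Xi(t,t')=\Xi(\hat t,\hat t')$.
Repeating this along $L$, we see that $\Xi(t,t')$ is invariant under the stabiliser of $L$.
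It is regular outside the arc $C_2=C_0'\cup S_0'$, which contains only one endpoint of $L$.
By (N2) it vanishes, and so does $\Xi(t',t)$.
Thus $u=u_t$ is independent of $t$, and hence $u\in\Harm(\sigma)$.

It remains to show that $u=0$ implies $[J]=0$ for every $J$.
If $u=0$, then $-[J]$ is the sum of the functions attached to the other arcs of its tile.
So $[J]$ is regular outside the initial point $p$ and the terminal point $q$ of $J$.
By Lemma \ref{analysis}, we can write uniquely $[J]=[J]^-+[J]^+$, with $[J]^-$ regular outside $p$ and $[J]^+$ regular outside $q$.
By uniqueness, this decomposition is equivariant.

Let $J=J_0,J_1,J_2,\dots$ be the successive descendants with initial point $p$.
The function $[J_k]^--[J_{k+1}]^-$ is regular everywhere, so it is zero.
As $\cJ/H$ is finite, $J_l=hJ_k$ for some $k<l$ and $h\in H$.
This $h$ fixes $p$, and $h\ne1$ by \eqref{nest}.
Hence $[J]^-$ is invariant under a non-trivial power of $\gamma_p$, and it vanishes by (N2).
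In the same way $[J]^+=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compare}]
Combine Lemmas \ref{periods}, \ref{graph} and \ref{glue}.
\end{proof}

\section{Unstable bundles}\label{unstable}

In this section we assume that $\nu\ll m$, and we shall prove the following.

\begin{prop}\label{core}
There is an $H$-equivariant holomorphic or antiholomorphic map $\Phi:Z\to\D$.
\end{prop}

We first remove the error term in \eqref{hodge}.

\begin{lem}\label{slopes}
Every finite-dimensional representation $\sigma$ of $H$ satisfies
$$\|\sigma_Y\|\le\|\sigma_X\|+\|\sigma_{\bar X}\| .$$
\end{lem}
\begin{proof}
Twisting by a character does not change slopes.
By Proposition \ref{compare}, \eqref{hodge} and (S1), every representation $\sigma$ of dimension $r$ satisfies
$$d^+(\sigma_Y)\le d^+(\sigma_X)+d^+(\sigma_{\bar X})+Cr,$$
where $C$ depends only on the genera.
We apply this to $\sigma^{\otimes k}$.
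For a bundle $\cV$ of rank $r$ and degree zero, (S2) shows that $r^{-k}d^+(\cV^{\otimes k})$ is the expected positive part of a sum of $k$ independent, uniformly chosen slopes of $\cV$.
These have mean zero and variance $\|\cV\|^2/r$.
By the central limit theorem,
$$\frac{d^+(\cV^{\otimes k})}{r^k\sqrt k}\longrightarrow\frac{\|\cV\|}{\sqrt{2\pi r}} .$$
Dividing the inequality by $r^k\sqrt k$ and letting $k\to\infty$ proves the lemma.
\end{proof}

Lift $H$ to $\mathrm{SU}(1,1)$, and let $E$ be the resulting representation on $\C^2$.
The vectors $(z,1)$ span a line subbundle of $E_Y$ whose square is the canonical bundle.
So the slopes of $E_Y$ are $\pm(g-1)$.
The bundle $\D\times\C^2$ has the invariant metric
$$|v|_z^2=\frac{|v_1-zv_2|^2+|v_2-\bar zv_1|^2}{1-|z|^2},$$
which we pull back to $Z$ by $F$.
Let $\ell_z$ be the linear form $\ell_z(v)=v_1-zv_2$.
For $|w|>1$, define on $\D$
$$\kappa_w=\frac{\ell_z\,dz}{(z-w)^3},\qquad Q_w=-\frac{\ell_z^2}{2(z-w)^2}.$$
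Thus $\kappa_w$ is a holomorphic $1$-form with values in linear forms, and $Q_w$ is a function with values in quadratic forms.
The derivative of $\ell_z/(z-w)$ is $-\ell_w/(z-w)^2$, and hence
\begin{equation}\label{primitive}
dQ_w=\ell_w\,\kappa_w .
\end{equation}
In the invariant metrics on $Z$, with constants depending on $w$, we have
\begin{equation}\label{sizes}
|F^*\kappa_w|\le C\delta^{3/2},\qquad|Q_w\circ F|\le C\delta,\qquad|\ell_w|\le C\delta^{-1/2}.
\end{equation}
By Cauchy's estimates, the first bound also holds for the covariant derivatives of $F^*\kappa_w$.
Fix a sequence $(w_j)$ which is dense in $\{|w|>1\}$.

\begin{lem}\label{lift}
After replacing $X$ by $\bar X$ if necessary, there are a Hermitian holomorphic bundle $M$ on $X$, of positive degree and constant central curvature, and a non-zero holomorphic homomorphism $\pi:M\to E_X$ with the following property.
For every $j$ there is a smooth section $s_j$ of $M^*$ over $Z$ such that
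$$\bar\partial s_j=(F^*\kappa_{w_j})^{0,1}\circ\pi,\qquad|s_j|\le C_j\delta .$$
\end{lem}
\begin{proof}
We shall first solve the equation on finite coverings.
Take a decreasing sequence of normal subgroups $H_n$ of finite index in $H$ with trivial intersection.
The Poincar\'e series $\kappa_{j,n}=\sum_{h\in H_n}h\cdot\kappa_{w_j}$ converges because $3/2>1$, and it tends to $\kappa_{w_j}$ locally uniformly as $n\to\infty$.

Fix $n$, and let $W$ be the sum of $n$ copies of the permutation representation on $H/H_n$.
An invariant $W$-valued form is the same thing as an $n$-tuple of $H_n$-invariant scalar forms.
So $\kappa_{1,n},\dots,\kappa_{n,n}$ define a holomorphic $1$-form $\kappa$ on $Y$ with values in $\operatorname{Hom}(E_Y,W_Y)$.
Identify $W$ and $E$ with their duals by their invariant symmetric and symplectic forms.
The transpose of $\kappa$ is then a form $\kappa^\dagger$ with values in $\operatorname{Hom}(W_Y,E_Y)$.
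Let $\nabla$ be the flat connection on $W_Y\oplus E_Y$, and for $\tau\in\C$ put
$$\nabla_\tau=\nabla+\begin{pmatrix}0&\kappa\\ \tau\kappa^\dagger&0\end{pmatrix}.$$
This connection is holomorphic, and hence flat.
Pull it back by the map $X\to Y$ induced by $F$, and let $\cV_\tau$ and $\cV'_\tau$ be the resulting holomorphic bundles on $X$ and $\bar X$.
Lemma \ref{slopes} gives
\begin{equation}\label{lower}
\|\cV_\tau\|+\|\cV_\tau'\|\ge\|W_Y\oplus E_Y\|=\sqrt2\,(g-1)\ge\sqrt2 .
\end{equation}

For $\tau\ne0$, conjugation by constant block diagonal matrices shows two things.
First, the dual of $\nabla_\tau$ is isomorphic to $\nabla_{-\tau}$.
Secondly, $\nabla_\tau$ is isomorphic to the connection with off-diagonal entries $\sqrt\tau\,\kappa$ and $\sqrt\tau\,\kappa^\dagger$, which tends to $\nabla$ as $\tau\to0$.
Put $N=\max\{1,d^+(E_X),d^+(E_{\bar X})\}$, which does not depend on $n$.
As $W$ is unitary, (S3) shows that $d^+(\cV_\tau)$ and $d^+(\cV'_\tau)$ are at most $N$ for small $\tau\ne0$.

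A bundle of degree zero satisfies $\|\cV\|^2\le d^+(\cV)(\mu_{\max}-\mu_{\min})$.
By \eqref{lower}, one of $\cV_\tau,\cV'_\tau$ therefore has a slope of absolute value at least $1/(4N)$.
By duality, one of $\cV_{\pm\tau},\cV'_{\pm\tau}$ has $\mu_{\max}\ge1/(4N)$.
Applying (S3) to the original family $\nabla_\tau$, we conclude that one of $\cV_0,\cV_0'$ has $\mu_{\max}\ge1/(4N)$.
Passing to a subsequence and replacing $X$ by $\bar X$ if necessary, we may assume that it is $\cV_0$ for every $n$.

The bundle $\cV_0$ is an extension $0\to W_X\to\cV_0\to E_X\to0$.
Let $M_n$ be a stable subbundle of largest slope.
Since $W_X$ has no subsheaf of positive degree, the projection $\pi_n:M_n\to E_X$ is non-zero and $\deg M_n\le N$.
Hence $M_n$ has rank at most $4N^2$.
The $W$-component of the inclusion of $M_n$, with its sign changed, gives $H_n$-invariant sections $s_{j,n}$ of $M_n^*$ over $Z$, for $j\le n$, such that
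\begin{equation}\label{dbar}
\bar\partial s_{j,n}=(F^*\kappa_{j,n})^{0,1}\circ\pi_n .
\end{equation}

We now let $n\to\infty$.
Give $M_n$ the metric of (S4), and scale the inclusion so that $\sup|\pi_n|=1$.
After passing to a subsequence, the ranks and degrees are constant, and the connections converge smoothly on a fixed Hermitian bundle.
Let $M$ be the limit.
By elliptic regularity, we may assume that $\pi_n$ converges smoothly to a non-zero holomorphic $\pi:M\to E_X$.

Fix $j$.
On sections of $M_n^*$ we have the Bochner formula $2\bar\partial^*\bar\partial=\nabla^*\nabla+a$, where $a$ is a positive constant independent of $n$.
By \eqref{sizes}, \eqref{dbar} and Kato's inequality,
$$(a-\Delta)|s_{j,n}|\le C\sum_{h\in H_n}\delta^{3/2}\circ h$$
in the sense of distributions.
The right side is bounded independently of $n$.
Let $b_a=(a-\Delta)^{-1}\delta^{3/2}$ on $Z$.
The maximum principle on the closed surface $Z/H_n$ shows that the $s_{j,n}$ are uniformly bounded, and that
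$$|s_{j,n}|\le C\sum_{h\in H_n}b_a\circ h .$$
Since $\delta^{3/2}$ is integrable, so is $b_a$.
The sum of the terms with $h\ne1$ therefore tends to zero in $L^1_{\mathrm{loc}}$.
By elliptic regularity, a subsequence of $s_{j,n}$ converges to a solution $s_j$ of the required equation with $|s_j|\le Cb_a$.

Finally, the function $b$ of Lemma \ref{naim} satisfies $(a-\Delta)b\ge ab\ge C^{-1}\delta^{3/2}$.
Since $b_a$ is the least non-negative supersolution of $(a-\Delta)v=\delta^{3/2}$, we have $b_a\le Cb\le C'\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Take $M$, $\pi$ and $s_j$ as in Lemma \ref{lift}.
Consider the section of $\operatorname{Sym}^2M^*$ over $Z$ given by
$$q_j=(\ell_{w_j}\circ\pi)\,s_j-(Q_{w_j}\circ F)\circ\pi .$$
It is holomorphic by \eqref{primitive}, and $|q_j|\le C\delta^{1/2}$ by \eqref{sizes}.
The bundle $\operatorname{Sym}^2M^*$ has negative curvature, so $|q_j|^2$ is subharmonic.
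As it tends to zero at infinity, $q_j=0$.

Suppose that $\pi(v)=(w_j,1)$ for some $v$ in the fibre of $M$ at $x\in Z$.
The first term of $q_j(v)$ vanishes, whereas $Q_{w_j}$ takes the value $-1/2$ on $(w_j,1)$ at every point of $\D$.
This contradicts $q_j=0$.
So the image of $\pi$ contains no vector $(w_j,1)$ at any point.
In particular, $\pi$ has rank one outside a discrete set $\Sigma\subset Z$.

The image line of $\pi$ defines an equivariant holomorphic map $\Phi:Z\to\widehat\C$, which is not constant because $H$ is non-elementary.
The open set $\Phi(Z\setminus\Sigma)$ contains no $w_j$, and hence lies in $\overline\D$.
By continuity and the open mapping theorem, $\Phi(Z)\subset\D$.
If $X$ was replaced by $\bar X$, then $\Phi$ is antiholomorphic for the original structure.
\end{proof}

\section{Measurable rigidity}

In this section we shall prove the results stated in the introduction.

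\begin{proof}[Proof of Theorem \ref{thm:harm}]
A holomorphic or antiholomorphic map from a K\"ahler manifold to a Riemann surface pulls harmonic functions back to harmonic functions.
So if $\rho$ is induced by such a map, with equivariant lift $\Phi:Z\to\D$, then $\nu_x=m_{\Phi(x)}$.

When $X$ is a Riemann surface, the converse is Proposition \ref{core}.
In general, the theorem of Siu and Beauville (see \cite[Chapter 2]{ABCKT}) gives a holomorphic map with connected fibres from $X$ onto a closed Riemann surface $X'$ such that $\rho$ factors through $\pi_1(X')$.
It lifts to an $H$-equivariant holomorphic map between the two coverings, and this pulls back solutions of the Dirichlet problem to solutions.
Hence $X$ and $X'$ define the same harmonic measure class, and we can apply Proposition \ref{core} to $X'$.
\end{proof}

We now turn to the main theorem, which we restate briefly.

\begin{thm:main}
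Let $\rho$ be a homomorphism from a Fuchsian lattice $G$ onto a non-elementary Fuchsian group $H$, and $f$ a measurable equivariant map of the circle.
Then either $f$ is totally singular, or one of $f$ and $\bar f$ is the boundary function of an inner function, but not both.
\end{thm:main}

We shall remove the cusps by filling them in.
For this we need the following lemma.

\begin{lem}\label{cusp}
If $f$ is non-singular, then $\rho$ sends no parabolic element to a hyperbolic element.
\end{lem}
\begin{proof}
Suppose that $\rho(g_0)$ has translation length $l>0$ for a primitive parabolic $g_0\in G$.
Write $|g|$ for the hyperbolic distance from $0$ to $g(0)$, and call $g\in G$ {\it long} if $|\rho(g)|\ge2|g|$.

We use the divergence case of Khintchine's theorem for Fuchsian lattices \cite{Pa,Su2}, applied to the series $\sum1/(k\log k)$.
It says that for almost every $\xi$, the ray from $0$ to $\xi$ makes infinitely many excursions into the cusp of $g_0$ which start at a time $T$ and wind around the cusp $n$ times with $|n|\ge cT\log T$.
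Here $T\to\infty$ along the excursions.
The two ends of such an excursion lie within a bounded distance of $g(0)$ and $gg_0^n(0)$ for some $g\in G$.
Both $|g|$ and $|gg_0^n|$ are at most $T+2\log|n|+C=o(|n|)$, whereas $|\rho(g)|+|\rho(gg_0^n)|\ge l|n|$.
So one of these two elements is long once $T$ is large.
Thus almost every $\xi$ is a non-tangential limit of points $g(0)$ with $g$ long.

Since $f_*m\ll m$, for every $h\in H$ there is an arc $I_h$ with $m(I_h)\le Ce^{-|h|}$ and $h_*f_*m(I_h)\ge1/2$.
Let $U_R$ be the union of the arcs $I_{\rho(g)}$ over the long elements with $|g|\ge R$.
Then
$$m(U_R)\le C\sum_{|g|\ge R}e^{-2|g|}\longrightarrow0\qquad(R\to\infty).$$
On the other hand, the harmonic function $z\mapsto m_z(f^{-1}U_R)$ is at least $1/2$ at $g(0)$ for each of these elements.
By Fatou's theorem, $f_*m(U_R)=1$ for every $R$.
This contradicts absolute continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
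If $f$ or $\bar f$ is the boundary function of an inner function, let $\Phi$ be the Poisson integral of $f$.
It is not constant, because $H$ is non-elementary.
The maps $\Phi\circ g$ and $\rho(g)\circ\Phi$ have the same boundary values, so $\Phi$ is equivariant.
By Lemma \ref{basic}, $f$ is non-singular, and the two cases exclude each other.

Suppose now that $f$ is not totally singular.
By Lemma \ref{basic}, it is non-singular and $H$ is a lattice.
As $|f|=1$, it suffices to show that $f$ or $\bar f$ lies in the Hardy space $H^2$.
By Selberg's lemma, we may pass to subgroups of finite index and assume that $G$ and $H$ are torsion-free.

For large $k$, fill each puncture of $\D/H$ with a cone point of order $k$, and uniformise the resulting compact orbifold as $\D/H_k$.
The inclusion lifts to a holomorphic map $\Psi_k:\D\to\D$, equivariant for a surjection $H\to H_k$.
If there are no punctures, we take $H_k=H$ and $\Psi_k=\mathrm{id}$.
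The hyperbolic derivative of $\Psi_k$ is at most $1$ by the Schwarz lemma, and the mean of its square over $\D/H$ tends to $1$ by the Gauss--Bonnet formula.
After passing to a subsequence and conjugating $H$ and $H_k$, we may therefore assume that $\Psi_k(0)=0$ and $\Psi_k'(0)\to1$.
By Lemma \ref{basic}, $\Psi_k$ is inner, and so
$$\int|\Psi_k^*(\xi)-\xi|^2\,dm(\xi)=2-2\operatorname{Re}\Psi_k'(0)\longrightarrow0 .$$
Put $f_k=\Psi_k^*\circ f$.
This map is non-singular and equivariant for the composition $\rho_k:G\to H\to H_k$.
Since $f_*m\ll m$, we have $f_k\to f$ in measure, and hence in $L^2(m)$.
It is therefore enough to show that $f_k$ or $\bar f_k$ lies in $H^2$ for each $k$.

Take a torsion-free subgroup $H'$ of finite index in $H_k$, and put $G'=\rho_k^{-1}(H')$.
By Lemma \ref{cusp}, $\rho_k$ kills every parabolic element of $G'$.
So it induces a surjection $\pi_1(X)\to H'$, where $X$ is the closed Riemann surface obtained by filling in the punctures of $\D/G'$.
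The associated covering $Z$ contains $\D/\ker\rho_k$ as the complement of a discrete set.
Let $x_0\in Z$ be the image of $0$.

We claim that $\nu_{x_0}=(f_k)_*m$.
For a continuous function $\varphi$, the Poisson integral of $\varphi\circ f_k$ descends to a bounded harmonic function on $\D/\ker\rho_k$.
This extends to a harmonic function $U_\varphi$ on $Z$.
Let $x\in Z$ tend to $\xi\in S^1$, and choose $h\in H'$ with $hx_0$ at a bounded distance from $x$.
By Harnack's inequality,
$$|U_\varphi(x)-\varphi(\xi)|\le C\,U_{|\varphi-\varphi(\xi)|}(hx_0)=C\int|\varphi\circ h-\varphi(\xi)|\,d\big((f_k)_*m\big).$$
The right side tends to zero, because $h(0)\to\xi$ and $(f_k)_*m$ has no atoms.
Hence $U_\varphi$ has boundary values $\varphi$, which proves the claim.

Thus $\nu_{x_0}\ll m$, and Proposition \ref{core} gives an equivariant holomorphic or antiholomorphic map $Z\to\D$.
Its composition with $\D\to Z$ is equivariant for $G'$.
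By Lemma \ref{basic}, the boundary function of this composition is $f_k$.
This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:klein}]
A Riemann map $R:\D\to\Omega$ conjugates a cocompact Fuchsian group to $H$.
By Mj \cite{Mj}, $\Lambda_H=\partial\Omega$ is locally connected, so $R$ extends continuously to $S^1$.
The extension $\widehat R$ is the Cannon--Thurston map, and $\widehat R_*m$ is the harmonic measure of $\Omega$.
By \cite[Lemma 4.4]{JO}, the set of points $\xi$ with $\widehat R^{-1}(\widehat R(\xi))\ne\{\xi\}$ is a Borel null set.

Suppose that $f_*m$ is not singular with respect to $\widehat R_*m$.
Then it is absolutely continuous, by the argument of Lemma \ref{basic}(1).
Hence $\widehat R^{-1}\circ f$ is defined almost everywhere, equivariant and non-singular.
By Theorem \ref{thm:main}, it is the boundary function of an equivariant holomorphic or antiholomorphic map $\Phi:\D\to\D$.
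Then $f$ is the boundary function of $R\circ\Phi$.
\end{proof}

\end{document}
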